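\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoreme}{Theorem}
\renewcommand{\thetheoreme}{\Alph{theoreme}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}\newcommand{\HH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\rot}{\mathrm{rot}}
\newcommand{\Area}{\mathrm{Area}}\newcommand{\CS}{\mathrm{CS}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title[Conservative actions determined by rotation vectors]{Conservative actions of surface groups that are determined by their rotation vectors}
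\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the fundamental group of a closed surface act symplectically on a torus $\T^{2n}$, and suppose that its action on homology is a maximal representation. We prove that the action is semi-conjugate to the affine action defined by its mean rotation vectors. If it is smooth and contains an Anosov element, the two actions are smoothly conjugate. So the global rigidity known for higher rank lattices holds for surface groups in the symplectic category.

In dimension two the same argument shows that certain pairs of area preserving bi-Lipschitz homeomorphisms, of a closed surface of any positive genus, are determined by their commutator.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} Rotation vector, global rigidity, maximal representation

\medskip
\noindent{\bf MSC 2020:} 37C85, 37E30, 37E45, 37D20

\tableofcontents

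\section{Introduction}

\subsection{Rotation vector and affine part}

Let $M$ be a closed connected manifold and $\varphi$ a homeomorphism of $M$ preserving a Borel probability measure $\lambda$. A homotopy $I$ from the identity to $\varphi$ gives a path $I(z)$ from each point $z$ to its image. The \emph{rotation vector} $\rot_I(\lambda)\in H_1(M,\R)$ is the class whose value on a closed $1$-form $a$ is $\int_M(\int_{I(z)}a)\,d\lambda(z)$ (see \cite{Sc}).

Rotation theory asks how much of the dynamics can be read from such averages. On a surface of genus at least two, Guih\'eneuf, Le Calvez and Passeggi \cite{GLP} find infinitely many periodic orbits as soon as a measure with total support has a rotation vector of rational direction. Their proof builds on \cite{Lel} and is organized around the intersection number of two rotation vectors. For a single map, the rotation vector of the area cannot determine the dynamics, since it ignores Hamiltonian perturbations. We will see that for suitable groups it does. The reason is again an averaged intersection number.

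Fix a vector space $V$ of dimension $2n$ with a symplectic form $\langle\,,\rangle$. We consider a manifold $M$ with a closed $V$-valued $1$-form $\theta$, of one of two kinds:
\begin{itemize}
\item a \emph{torus} $\T^{2n}$, the quotient of $V$ by a lattice, with $\theta=dx$;
\item a \emph{translation surface}, meaning a closed Riemann surface of genus at least two with a non zero holomorphic $1$-form $\theta$; here $V=\C$ and $\langle\,,\rangle$ is the determinant.
\end{itemize}
Set $\omega(X,Y)=\langle\theta X,\theta Y\rangle$, orient $M$ so that $\omega^n\geq0$, and set $\vol=\int_M\omega^n$. The probability measure $\lambda=\omega^n/\vol$ has total support.

A bi-Lipschitz homeomorphism $f$ is \emph{symplectic} if $f^*\omega=\omega$. A bi-Lipschitz homeomorphism $A$ is \emph{affine} if $A^*\theta=\rho(A)\theta$ for some $\rho(A)\in\Sp(V)$. On a translation surface these are the usual orientation preserving affine homeomorphisms, which are bi-Lipschitz because they are homogeneous of degree one near the zeros of $\theta$.

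Let $\HH$ be the set of symplectic bi-Lipschitz homeomorphisms that are joined to the identity by a homotopy $I$ with $\rot_I(\lambda)=0$. Rotation vectors add under composition, so $\HH$ is a group. It is normalized by the affine maps. Hence
$$\G=\{\varphi A\mid \varphi\in\HH,\ A\text{ affine}\}$$
is a group. The \emph{linear part} $\rho(\varphi A)=\rho(A)$ is read on the cohomology class of $\theta$, and it defines a morphism $\rho:\G\to\Sp(V)$.

On a torus, $\G$ contains every symplectic bi-Lipschitz homeomorphism $f$. Indeed, let $\rho(f)$ be the action of $f$ on $H_1(\T^{2n},\R)=V$ and let $\tilde f$ be a lift of $f$. The map
$$x\longmapsto \rho(f)x+\int_{\T^{2n}}\big(\tilde f(z)-\rho(f)z\big)\,d\lambda(z)$$
lifts the unique affine map $A_f$ such that $fA_f^{-1}\in\HH$. We call $A_f$ the \emph{affine part} of $f$. The map $f\mapsto A_f$ is a morphism, which records only the homotopy class and the mean rotation vector.

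\subsection{The main theorems}

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus $k\geq2$. A representation $\Gamma\to\Sp(V)$ is \emph{maximal} if its Toledo invariant is extremal in the Milnor--Wood inequality. The properties that we need are recalled in Paragraph~\ref{ss.maximal}.

\begin{theoreme}\label{th:A}
Let $\alpha$ be an action of $\Gamma$ on $\T^{2n}$ by symplectic bi-Lipschitz homeomorphisms, whose linear part $\rho\circ\alpha$ is maximal.
\begin{enumerate}
\item There exists a continuous map $h:\T^{2n}\to\T^{2n}$, homotopic to the identity, such that
$$h\circ\alpha(\gamma)=A_{\alpha(\gamma)}\circ h\quad\text{for every }\gamma\in\Gamma.$$
\item If the action is of class $C^\infty$ and some $\alpha(\gamma)$ is Anosov, then $h$ is a symplectic $C^\infty$ diffeomorphism.
\end{enumerate}
\end{theoreme}

The action is not supposed to be close to an affine one, and (1) contains no dynamical hypothesis. The simplest example of a maximal linear part is on $\T^4$. The matrices
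$$\begin{pmatrix}x+y\sqrt3&-z-t\sqrt3\\ z-t\sqrt3&x-y\sqrt3\end{pmatrix},\qquad x,y,z,t\in\Z,$$
form an order in a division algebra, and a lattice in $V=M_2(\R)=\R^2\oplus\R^2$. Those of determinant one form a cocompact lattice of $\mathrm{SL}(2,\R)$. Any torsion free subgroup of finite index is a surface group, and its action by left multiplication is maximal. Audibert \cite{Au} has constructed Zariski dense maximal representations into $\Sp(2n,\Z)$ for every even $n$.

The group $\mathrm{SL}(2,\Z)$ contains no closed hyperbolic surface group. So in dimension two we let a surface with boundary play the role of the closed one. We write $[f,g]=fgf^{-1}g^{-1}$.

\begin{theoreme}\label{th:B}
Let $M$ be $\T^2$ or a translation surface, and let $A$, $B$ be affine maps such that $\operatorname{tr}[\rho(A),\rho(B)]<-2$. If $\varphi,\psi\in\HH$ satisfy
$$[\varphi A,\psi B]=[A,B],$$
then $\varphi=\psi=\Id$.
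\end{theoreme}

Consequently, an element of $\HH$ that conjugates $[\varphi A,\psi B]$ to $[A,B]$ also conjugates $\varphi A$ to $A$ and $\psi B$ to $B$. The matrices $\left(\begin{smallmatrix}5&3\\3&2\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$ give an example, the trace being $-34$.

Theorem~\ref{th:A} has the following application. Its second item is an exact form, for these actions, of the link between rational rotation and periodic orbits.

\begin{corollary}
Let $\alpha$ be a symplectic $C^\infty$ action of $\Gamma$ on $\T^{2n}$ with maximal linear part.
\begin{enumerate}
\item If its generators are sufficiently $C^1$-close to those of a given affine action, then $\alpha$ is smoothly conjugate to its affine part.
\item Suppose that $\alpha$ has an Anosov element. Then it has a finite orbit if and only if, for some choice of origin, the translation parts of the maps $A_{\alpha(\gamma)}$ are all rational. In that case finite orbits are dense.
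\end{enumerate}
\end{corollary}

\begin{proof}
Non trivial elements have hyperbolic linear parts (Theorem~\ref{th:BILW}), and being Anosov is an open condition. This gives (1).

For (2) we may suppose that $\alpha$ is affine. If there is a finite orbit, place the origin on it. The points of this orbit are periodic for a hyperbolic automorphism in the stabilizer of the origin, so they are rational. They are precisely the translation parts. Conversely, if the translation parts of the generators have order dividing $N$, then the points of order dividing $jN$ form a finite invariant set for every $j\geq1$.
\end{proof}

\begin{remark*}
For a single map with hyperbolic linear part, the semi-conjugacy is due to Franks \cite{Fr}. For higher rank lattices, after work of Hurder \cite{Hu}, Margulis--Qian \cite{MQ} and many others, Brown, Rodriguez Hertz and Wang \cite{BRW} proved the analogues of (1) and (2) for actions with hyperbolic linear data that lift to the universal cover. They need no invariant form, but higher rank is essential to their method.

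Theorem~\ref{th:A} has the same shape, for groups that surject onto free groups and whose representations can be deformed. To our knowledge, no global rigidity theorem of this kind was known for surface groups acting on tori. The closest analogue is on the circle, where Matsumoto \cite{Ma} and Ghys \cite{Gh1} proved the topological and the smooth rigidity of actions with maximal Euler number.
\end{remark*}

\begin{remark*}
The main point of Theorem~\ref{th:A} is the existence of $h$. For perturbations of actions of Zariski dense groups, the smoothness of a conjugacy that is assumed to exist was studied in \cite{GHS}. The use of wave front sets for such regularity questions is borrowed from \cite{FKS}.
\end{remark*}

\begin{remark*}
Maximality cannot be dropped. Let $\Gamma$ act through a free group generated by two hyperbolic automorphisms, and conjugate one generator by a non trivial Hamiltonian diffeomorphism. The semi-conjugacy of each generator is unique up to a translation, so there is no common one.
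\end{remark*}

\begin{remark*}
Two questions are not settled here. We do not know whether $h$ is injective when there is no Anosov element. We also do not prove Theorem~\ref{th:B} for homeomorphisms that are merely continuous, as those of \cite{GLP} are, because the function $C$ of Proposition~\ref{prop:triangle} involves first derivatives.
\end{remark*}

\subsection{Idea of the proof}

To $f\in\G$ we attach a function $u_f:M\to V$ of mean zero, which measures its displacement from the affine model. This defines an affine action of $\G$ on the space $W$ of continuous maps from $M$ to $V$, and a semi-conjugacy is a fixed point of this action. Averaging $\langle\,,\rangle$ over $M$ gives an invariant symplectic form on $W$. The relation of the surface group draws a closed polygon in $W$, and we compute the area of this polygon in two ways.

In Section~\ref{s.cocycle} we show that the area is zero. This is where the invariance of $\omega$, and not only of $\lambda$, is used. In Section~\ref{s.polygons} we replace the polygon, without changing its area, by one whose sides have Lagrangian directions. Maximality puts these directions in cyclic order, and the area becomes a sum of squares. So the new polygon is reduced to a point, which turns out to be fixed by the whole group.

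\section{Definitions, notations and preliminaries}

\subsection{Lipschitz forms}

The differential forms that we use are finite sums of terms $g_0\,dg_1\wedge\dots\wedge dg_j$, where the $g_i$ are Lipschitz. Mollifying the $g_i$ gives approximations whose derivatives are uniformly bounded and converge almost everywhere. It follows that the Leibniz rule and Stokes' formula on $M$ hold. Stokes' formula also holds on $K\times M$, where $K$ is a segment or a triangle, if the $g_i$ are polynomial in the variable of $K$ or are independent of it near $\partial K$. We only pull back smooth forms by Lipschitz maps, and general forms by bi-Lipschitz maps. Both operations commute with $d$. A closed $1$-form with zero cohomology class has a Lipschitz primitive.

For a $V$-valued $1$-form $a$ and a $V$-valued function $U$, set
$$\omega_a(X,Y)=\langle aX,aY\rangle,\qquad \sigma(a,U)=\langle U,\,a+\tfrac12dU\rangle.$$
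On a manifold of any dimension we have $\omega_a^{\,n+1}=0$, because $\dim V=2n$. If $a$ is closed, expanding both sides gives
\begin{align}
d\sigma(a,U)&=\omega_{a+dU}-\omega_a,\label{eq:d}\\
\sigma(a,U+U')&=\sigma(a,U)+\sigma(a+dU,U')+\tfrac12\,d\langle U,U'\rangle.\label{eq:add}
\end{align}

\subsection{Monotone sequences of Lagrangians}

Let $L_1,L_2,L_3$ be pairwise transverse Lagrangian subspaces of $V$. The triple is \emph{positive} if $\langle v_1,v_2\rangle>0$ whenever the vectors $v_i\in L_i$ have sum zero and are not all zero. It is \emph{negative} if $\langle v_1,v_2\rangle<0$ for all such vectors. These are the triples of extremal Maslov index. A finite sequence of pairwise transverse Lagrangians is \emph{monotone} if its increasing triples are all positive or all negative.

When $n=1$, the sign of three distinct lines $\R e_i$ is the sign of $\langle e_1,e_2\rangle\langle e_2,e_3\rangle\langle e_3,e_1\rangle$. A sequence is then monotone exactly when it is cyclically ordered in the projective line.

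\begin{lemma}\label{le:fourlines}
Let $A,B\in\mathrm{SL}(2,\R)$ and let $e$ be an eigenvector of $[A,B]$ with eigenvalue $\mu<0$. The lines spanned by
$$e_0=e,\quad e_1=Ae,\quad e_2=ABe,\quad e_3=ABA^{-1}e$$
are distinct and cyclically ordered.
\end{lemma}

\begin{proof}
If $Ae=\kappa e$, then $BA^{-1}B^{-1}e=(\mu/\kappa)e$, so $\mu/\kappa=\kappa^{\pm1}$ and $\mu>0$. If $Be=\kappa e$, then $ABA^{-1}e=\mu\kappa e$, and again $\mu>0$. Hence $a=\langle e,Ae\rangle$ and $b=\langle e,Be\rangle$ are non zero. Writing $d_{ij}=\langle e_i,e_j\rangle$, we get
$$d_{01}d_{12}d_{23}d_{30}=a\cdot b\cdot(-a)\cdot(-b/\mu)<0.$$
If $e_2=ce_0$, this product would be $(c\,d_{01}d_{03})^2$. So $d_{02}\neq0$. It follows that $d_{01}d_{12}d_{20}$ and $d_{02}d_{23}d_{30}$ are non zero and have the same sign, which proves the lemma.
\end{proof}

\subsection{Surface groups and maximal representations}\label{ss.maximal}

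We realize
$$\Gamma=\langle a_1,b_1,\dots,a_k,b_k\mid [a_1,b_1]\cdots[a_k,b_k]=1\rangle$$
as a cocompact Fuchsian group, acting on the circle at infinity $\mathbb S^1$. An element $\gamma\neq1$ has an attracting fixed point $\gamma^+$ and a repelling fixed point $\gamma^-$. Maximality will be used only through the following result of Burger, Iozzi, Labourie and Wienhard \cite{BILW}.

\begin{theorem}\label{th:BILW}
If $\varrho:\Gamma\to\Sp(V)$ is maximal, there exists an equivariant map $\xi\mapsto L(\xi)$ from $\mathbb S^1$ to the set of Lagrangians such that:
\begin{itemize}
\item cyclically ordered sequences of distinct points are sent to monotone sequences;
\item for $\gamma\neq1$, the eigenvalues of $\varrho(\gamma)$ have modulus $>1$ on $L(\gamma^+)$ and modulus $<1$ on $L(\gamma^-)$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{le:order}
For $0\leq j\leq4k$, let $\xi_j$ be the image of $a_1^+$ by the product of the first $j$ letters of the relation. Then $\xi_{4k}=\xi_0=\xi_1$ and $\xi_2=\xi_3$. Moreover, the points $\xi_3,\dots,\xi_{4k}$ are distinct and cyclically ordered, for one of the orientations of $\mathbb S^1$.
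\end{lemma}

\begin{proof}
The equalities follow from the relation and from $a_1a_1^+=a_1^+$. Let $o(\xi,\xi',\xi'')\in\{-1,0,1\}$ be the orientation of a triple, equal to $0$ if two of the points coincide. For any $\xi\in\mathbb S^1$, the cocycle $o(\gamma_0\xi,\gamma_1\xi,\gamma_2\xi)$ represents, up to sign, twice the Euler class, and the Euler number of a Fuchsian action is $\pm(2k-2)$ (see \cite{Gh2}). Triangulating the $4k$-gon from one vertex, we obtain
$$\sum_{j=1}^{4k-2}o(\xi_0,\xi_j,\xi_{j+1})=\pm(4k-4).$$
The first two terms vanish. So the $4k-4$ others are all equal to $1$, or all equal to $-1$.
\end{proof}

\subsection{Wave front sets}

A function is smooth if and only if its wave front set $\mathrm{WF}$ is empty, and the wave front set of a sum is contained in the union of those of its terms. We will use the following known fact (see \cite{Ll} and \cite{FKS}, or apply \cite[Lemma 1.9]{BGW} to the suspension flow).

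\begin{theorem}\label{th:WF}
Let $f$ be a $C^\infty$ Anosov diffeomorphism, and let $y$ be a continuous function, defined on an open set, that is locally constant along stable leaves. Then every covector in $\mathrm{WF}(y)$ vanishes on the stable subspace.
\end{theorem}

The reason is that the conditional densities of the volume are uniformly $C^\infty$ along local stable leaves, so that one can integrate by parts leaf by leaf.

\section{The displacement cocycle}\label{s.cocycle}

\subsection{An affine action}

The group $\G$ acts linearly on $V$-valued functions and forms by $f\cdot a=\rho(f)\,(f^{-1})^*a$. Affine maps fix $\theta$. So if $f=\varphi A$, the form $f\cdot\theta=(\varphi^{-1})^*\theta$ is cohomologous to $\theta$, and there is a unique Lipschitz function $u_f:M\to V$ such that
$$f\cdot\theta=\theta+du_f,\qquad\int_Mu_f\,d\lambda=0.$$
By uniqueness, $u_{fg}=u_f+f\cdot u_g$. Hence
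$$f*x=f\cdot x+u_f$$
defines an affine action of $\G$ on $W=C^0(M,V)$. Affine maps fix $0$. For a subspace $L\subset V$ we write $W(L)=C^0(M,L)$. The next two lemmas are Franks' argument \cite{Fr}.

\begin{lemma}\label{le:hyperbolic}
If $\rho(f)$ is hyperbolic, then $f$ has a unique fixed point in $W$.
\end{lemma}

\begin{proof}
Let $V^s$ and $V^u$ be the stable and unstable subspaces of $\rho(f)$. The operator $x\mapsto f\cdot x$ has spectral radius $<1$ on $W(V^s)$, and so has its inverse on $W(V^u)$. Therefore $x\mapsto x-f\cdot x$ is invertible.
\end{proof}

\begin{lemma}\label{le:semiconj}
Suppose that $M$ is a torus and that $f*q=q$. Then the map $h(z)=z+q(z)$ satisfies $h\circ f=A_f\circ h$.
\end{lemma}

\begin{proof}
Write $f=\varphi A_f$. The lift of $\varphi^{-1}=A_ff^{-1}$ with zero mean displacement is $\Id+u_f$. So $A_f\circ h\circ f^{-1}=\Id+u_f+f\cdot q=h$.
\end{proof}

Set $\Omega(x,y)=\int_M\langle x,y\rangle\,d\lambda$. We define the \emph{area} of a closed polygon of $W$ by
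$$\Area(x_1,\dots,x_N)=\sum_{j\in\Z/N\Z}\Omega(x_j,x_{j+1}).$$
It changes sign when the order is reversed, and it is additive when the polygon is cut along a diagonal. For a triangle it equals $\Omega(x_2-x_1,x_3-x_1)$. In particular it is invariant under the action $*$.

\subsection{Exactness}

The following lemma is the classical duality between flux and rotation vector (see \cite{Fa}). We give a proof that is valid in our setting.

\begin{lemma}\label{le:exact}
For $f,g\in\G$, the form $\sigma(f\cdot\theta,u_g-u_f)$ is exact.
\end{lemma}

\begin{proof}
This form is the pull back of $\sigma(\theta,u_{f^{-1}g})$ by $f^{-1}$, so we may suppose that $f=\Id$. Write $g=\psi^{-1}A$ with $\psi\in\HH$, so that $\psi^*\theta=\theta+du_g$. By \eqref{eq:d}, the form $\beta=\sigma(\theta,u_g)$ satisfies $d\beta=\psi^*\omega-\omega=0$.

Choose a homotopy $I:[0,1]\times M\to M$ from the identity to $\psi$ with $\rot_I(\lambda)=0$. After a small perturbation relative to the ends, it is Lipschitz and stationary near $t=0$ and $t=1$. Let $U(t,z)$ be the integral of $\theta$ along $I(z)|_{[0,t]}$. Then $I^*\theta=\theta+dU$. The function $U(1,\cdot)$ has mean zero, so it is equal to $u_g$. Set
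$$\zeta=\sigma(\theta,U),\qquad P=\sum_{j=0}^{n-1}(I^*\omega)^j\wedge\omega^{n-1-j}.$$
By \eqref{eq:d} we have $I^*\omega^n=\omega^n+d(\zeta\wedge P)$.

Let $a$ be a smooth closed $1$-form on $M$. Since $a\wedge\omega^n=0$ on $M$, integration over $[0,1]\times M$ gives
$$0=\int I^*a\wedge\omega^n+\int I^*a\wedge d(\zeta\wedge P).$$
The first integral is $\vol$ times the value of $\rot_I(\lambda)$ on $a$, so it vanishes. By Stokes' formula the second one is
$$-n\int_M\psi^*a\wedge\beta\wedge\omega^{n-1}=-n\int_Ma\wedge\beta\wedge\omega^{n-1}.$$
On a torus or on a surface, the pairing $(a,b)\mapsto\int a\wedge b\wedge\omega^{n-1}$ is non degenerate on $H^1(M,\R)$. So $\beta$ is exact.
\end{proof}

\subsection{The area of a triangle}

\begin{proposition}\label{prop:triangle}
There exists an antisymmetric function $C:\G\times\G\to\R$, invariant under simultaneous left multiplication, such that $C(f,g)=0$ if $u_f=u_g$, and such that for all $f_0,f_1,f_2\in\G$,
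$$\Area(u_{f_0},u_{f_1},u_{f_2})=C(f_0,f_1)+C(f_1,f_2)+C(f_2,f_0).$$
\end{proposition}

The left hand side is an averaged relative of the cocycle of Ismagilov, Losik and Michor \cite{ILM}, for which vanishing results can be found in \cite{GK}. The proof is a Chern--Simons transgression of the identity $\omega_a^{\,n+1}=0$. Kotschick and Morita \cite{KM} use the same kind of identity for foliated surface bundles.

\begin{proof}
For a $1$-form $\zeta$ on $K\times M$, where $K$ is a segment or a triangle, set
$$\CS(\zeta)=\zeta\wedge\sum_{j=0}^n(\omega+d\zeta)^j\wedge\omega^{n-j}.$$
As $\omega^{n+1}=0$, we have $d\,\CS(\zeta)=(\omega+d\zeta)^{n+1}$.

Write $\theta_i=f_i\cdot\theta$ and $v_{ij}=u_{f_j}-u_{f_i}$. Thus $\theta_j=\theta_i+dv_{ij}$ and $\omega_{\theta_i}=\omega$. By Lemma~\ref{le:exact}, the form $\sigma(\theta_i,v_{ij})$ has a unique primitive $S_{ij}$ of mean zero. On $[0,1]\times M$, with first coordinate $t$, define
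$$\zeta_{ij}=\sigma(\theta_i,tv_{ij})-d(tS_{ij}),\qquad J(f_i,f_j)=\int_{[0,1]\times M}\CS(\zeta_{ij}).$$
If $v_{ij}=0$, then $J(f_i,f_j)=0$. If $f_i$ and $f_j$ are multiplied on the left by $f$, then $\zeta_{ij}$ is pulled back by $\Id\times f^{-1}$. This map preserves $\omega$ and the orientation, so $J$ is unchanged.

Formula \eqref{eq:add}, applied to $v_{02}=v_{01}+v_{12}$, shows that the function
$$c=S_{01}+S_{12}-S_{02}+\tfrac12\langle v_{01},v_{12}\rangle$$
is constant. Taking the mean gives $2c=\Area(u_{f_0},u_{f_1},u_{f_2})$.

Now let $K=\{(s,t)\mid s,t\geq0,\ s+t\leq1\}$, and consider on $K\times M$
$$U=sv_{01}+tv_{02},\qquad\zeta=\sigma(\theta_0,U)-d(sS_{01}+tS_{02}).$$
By \eqref{eq:d} we have $\omega+d\zeta=\omega_{\theta_0+dU}$, whose $(n+1)$-th power is zero. So $\CS(\zeta)$ is closed. On the sides $t=0$ and $s=0$, the form $\zeta$ restricts to $\zeta_{01}$ and $\zeta_{02}$. On the side $s=1-t$ we have $U=v_{01}+tv_{12}$, and \eqref{eq:add} gives
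\begin{align*}
\zeta&=dS_{01}+\sigma(\theta_1,tv_{12})+\tfrac12d\big(t\langle v_{01},v_{12}\rangle\big)-d\big((1-t)S_{01}+tS_{02}\big)\\
&=\zeta_{12}+c\,dt.
\end{align*}
On each slice $\{t\}\times M$ the form $\omega+d\zeta_{12}$ is cohomologous to $\omega$. So the integral of $\CS(\zeta)$ over this side is $J(f_1,f_2)+(n+1)c\,\vol$. Stokes' formula now reads
$$J(f_0,f_1)+J(f_1,f_2)+(n+1)c\,\vol-J(f_0,f_2)=0.$$
With $C=-2J/((n+1)\vol)$ this becomes
$$\Area(u_{f_0},u_{f_1},u_{f_2})=C(f_0,f_1)+C(f_1,f_2)-C(f_0,f_2).$$
The case $f_2=f_0$ shows that $C$ is antisymmetric.
\end{proof}

\subsection{The area of a relation}\label{ss.relation}

Let $f_1,g_1,\dots,f_k,g_k\in\G$, where now $k\geq1$. Denote by $s_1,\dots,s_{4k}$ the letters of the word $[f_1,g_1]\cdots[f_k,g_k]$, and set
$$w_0=\Id,\qquad w_j=s_1\cdots s_j.$$
The letters come in pairs $s$, $s^{-1}$. So $\sum_jQ(s_j)=0$ for every function $Q$ that satisfies $Q(s^{-1})=-Q(s)$. We call such a function \emph{odd}.

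\begin{corollary}\label{co:zero}
Let $p\in W$. Suppose either that $w_{4k}=\Id$, or that $w_{4k}$ is affine and $p=0$. Then
$$\Area(w_1*p,\dots,w_{4k}*p)=0.$$
\end{corollary}

\begin{proof}
Suppose first that $p=0$, so that $w_j*p=u_{w_j}$ and $u_{w_{4k}}=u_{w_0}=0$. Cut the polygon into triangles with common vertex $u_{w_0}$. By Proposition~\ref{prop:triangle}, its area is
$$\sum_{j=1}^{4k}C(w_{j-1},w_j)+C(w_{4k},w_0)=\sum_{j=1}^{4k}C(\Id,s_j).$$
This is zero because $C(\Id,s^{-1})=C(s,\Id)=-C(\Id,s)$.

Suppose now that $w_{4k}=\Id$. The areas of the polygons associated to $p$ and to $0$ differ by
$$\sum_{j=1}^{4k}\Area(w_{j-1}*0,\,w_{j-1}*p,\,w_j*p,\,w_j*0)=\sum_{j=1}^{4k}Q(s_j),$$
where $Q(s)=\Area(0,p,s*p,s*0)$. The function $Q$ is odd, since $Q(s^{-1})=\Area(s*0,s*p,p,0)$.
\end{proof}

\section{Polygons with Lagrangian sides}\label{s.polygons}

In finite dimension, Meyer's signature formula \cite{Me} implies that the cup product on $H^1(\Gamma,V)$ is definite when $V$ is maximal. This section gives an elementary version of that phenomenon, with coefficients in $W$.

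\subsection{A sum of squares}

\begin{lemma}\label{le:squares}
Let $(L_1,\dots,L_N)$, $N\geq2$, be a monotone sequence of Lagrangians. Let $y_0,\dots,y_N\in W$ satisfy $y_N=y_0$ and $y_j-y_{j-1}\in W(L_j)$ for every $j$. If $\Area(y_1,\dots,y_N)=0$, then all the $y_j$ are equal.
\end{lemma}

\begin{proof}
We treat the case of positive triples, the other one being symmetric. The area is the integral over $z\in M$ of the area of the polygon $(y_j(z))$ of $V$. This is a continuous function of $z$, and $\lambda$ has total support. So it suffices to prove that such a polygon of $V$ has positive area unless it is reduced to a point.

We argue by induction on $N$. If $N=2$, the polygon is a point by transversality. If $N\geq3$, set $v_2=y_2-y_1$, and choose $v_1\in L_1$ and $v_3\in L_3$ with $v_1+v_2+v_3=0$. Set
$$y'=y_1-v_1=y_2+v_3.$$
The triangles $(y_0,y_1,y')$ and $(y',y_2,y_3)$ are parallel to $L_1$ and $L_3$ respectively, so their areas vanish. Hence
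$$\Area(y_1,\dots,y_N)=\Area(y',y_3,\dots,y_N)+\Area(y',y_1,y_2).$$
The first polygon on the right has its sides in $L_1,L_3,\dots,L_N$, so the induction hypothesis applies to it. The second one has area $\langle v_1,v_2\rangle$, which is positive unless $y'=y_1=y_2$. This proves the lemma.
\end{proof}

\subsection{Collapsing the polygon of a relation}

We keep the notations of Paragraph~\ref{ss.relation} and set $t_i=w_{4i-2}$ for $1\leq i\leq k$. Given $p\in W$ and a Lagrangian $L$, say that $s\in\G$ is \emph{transverse} if $\rho(s)L\cap L=\{0\}$, and \emph{neutral} if $\rho(s)L=L$ and $s*p=p$. Both properties pass from $s$ to $s^{-1}$.

\begin{proposition}\label{prop:collapse}
Suppose that:
\begin{enumerate}
\item either $w_{4k}=\Id$, or $w_{4k}$ is affine, $\rho(w_{4k})L=L$ and $p=0$;
\item every letter $s_j$ is transverse or neutral, and they are not all neutral;
\item the Lagrangians $\rho(w_j)L$, where $j$ runs increasingly through the indices of the transverse letters, form a monotone sequence.
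\end{enumerate}
Then there exists $q\in W$ that is fixed by $t_ig_it_i^{-1}$ whenever $f_i$ is transverse, and by $t_if_it_i^{-1}$ whenever $g_i$ is transverse.
\end{proposition}

\begin{proof}
Consider the affine subspace $E=p+W(L)$, and set $x_j=w_j*p$ and $E_j=w_j*E$. By (1) we have $x_{4k}=x_0$ and $E_{4k}=E_0$. The direction of $E_j$ is $W(\rho(w_j)L)$, so every polygon contained in $E_j$ has area zero. By Corollary~\ref{co:zero}, the polygon $(x_1,\dots,x_{4k})$ has area zero.

If $s$ is transverse, then $W=W(L)\oplus W(\rho(s)L)$. So $E$ and $s*E$ meet at a unique point $m(s)$, and $s*m(s^{-1})=m(s)$. For each transverse letter $s_j$, insert the point
$$y_j=w_{j-1}*m(s_j)\in E_{j-1}\cap E_j$$
between $x_{j-1}$ and $x_j$. This adds $Q(s_j)$ to the area, where $Q(s)=\Area(p,m(s),s*p)$. The function $Q$ is odd, because $Q(s^{-1})=\Area(s*p,m(s),p)$. So the enlarged polygon still has area zero.

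Let $j$ and $j'$ be cyclically consecutive indices of transverse letters. The letters between them are neutral, so $y_j$, $y_{j'}$ and all the vertices between them belong to $E_j$. We can therefore delete all the original vertices without changing the area. What remains is a polygon of area zero with vertices $y_j$, such that $y_{j'}-y_j\in W(\rho(w_j)L)$. By (3) and Lemma~\ref{le:squares}, all the $y_j$ are equal to one point $q$.

If $s_j=s$ and $s_l=s^{-1}$ are transverse, then
$$w_{j-1}*m(s)=q=w_{l-1}*m(s^{-1})=w_l*m(s),$$
so $w_lw_{j-1}^{-1}$ fixes $q$. For $s=f_i$ this element is $w_{4i-1}w_{4i-4}^{-1}=t_ig_it_i^{-1}$. For $s=g_i$ it is $w_{4i}w_{4i-3}^{-1}=t_if_i^{-1}t_i^{-1}$.
\end{proof}

\section{Proof of the main theorems}

We begin with the two dimensional statement, which is the shortest.

\begin{proof}[Proof of Theorem~\ref{th:B}]
Take $k=1$, $f_1=\varphi A$, $g_1=\psi B$ and $p=0$. The map $w_4=[A,B]$ is affine, and its linear part is hyperbolic with negative eigenvalues. Let $L$ be one of its eigenlines. By Lemma~\ref{le:fourlines}, the four letters are transverse and the lines $\rho(w_1)L,\dots,\rho(w_4)L$ form a monotone sequence.

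Proposition~\ref{prop:collapse} gives a point $q$ fixed by $t_1f_1t_1^{-1}$ and $t_1g_1t_1^{-1}$. As $t_1=f_1g_1$, these two elements generate the same group as $f_1$ and $g_1$. In particular $w_4$ fixes $q$. It also fixes $0$, so $q=0$ by Lemma~\ref{le:hyperbolic}. Thus $u_{f_1}=u_{g_1}=0$, which means that $\varphi$ and $\psi$ preserve $\theta$.

On the torus, they are translations with zero rotation vector. On a translation surface, they are holomorphic automorphisms homotopic to the identity, of a surface of genus at least two. In both cases $\varphi=\psi=\Id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}, (1)]
Set $f_i=\alpha(a_i)$ and $g_i=\alpha(b_i)$, so that $w_{4k}=\Id$. Let $\xi\mapsto L(\xi)$ be the map given by Theorem~\ref{th:BILW} for $\rho\circ\alpha$, and set $L=L(a_1^+)$. The linear part of $f_1$ is hyperbolic. Let $p$ be the unique fixed point of $f_1$ in $W$.

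The letter $f_1$ is neutral. With the notation of Lemma~\ref{le:order} we have $\rho(w_j)L=L(\xi_j)$, and $\xi_{j-1}\neq\xi_j$ for $j\notin\{1,3\}$. So all the letters but $s_1$ and $s_3$ are transverse. By the same lemma, the sequence $L(\xi_2),L(\xi_4),L(\xi_5),\dots,L(\xi_{4k})$ is monotone. Let $q$ be the point given by Proposition~\ref{prop:collapse}. We claim that it is fixed by $\alpha(\Gamma)$.

Let $G_i$ be the group generated by $f_i$ and $g_i$. Since $t_i=w_{4i}g_if_i$, for $i\geq2$ the point $q$ is fixed by
$$t_iG_it_i^{-1}=w_{4i}G_iw_{4i}^{-1}.$$
Moreover $w_{4i}^{-1}=[f_{i+1},g_{i+1}]\cdots[f_k,g_k]$. A decreasing induction on $i$ shows that $G_k,\dots,G_2$ fix $q$. Hence $w_4=[f_1,g_1]$ fixes $q$.

As $g_1$ is transverse, $t_1f_1^{-1}t_1^{-1}=[f_1,g_1]f_1^{-1}$ fixes $q$ too. So $f_1$ fixes $q$, and then so does $f_1^{-1}[f_1,g_1]=g_1f_1^{-1}g_1^{-1}$. Thus $q$ and $g_1^{-1}*q$ are both fixed by $f_1$, and they are equal by Lemma~\ref{le:hyperbolic}. The claim is proved, and Lemma~\ref{le:semiconj} shows that $h=\Id+q$ has the required property.
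\end{proof}

\begin{remark*}
The fixed point $q$ is unique, so it is fixed by the normalizer of $\alpha(\Gamma)$ in $\G$. Therefore Theorem~\ref{th:A} extends to symplectic actions of any group that contains $\Gamma$ as a normal subgroup, for instance to cocompact lattices of $\mathrm{SL}(2,\R)$ with torsion.
\end{remark*}

\begin{proof}[Proof of Theorem~\ref{th:A}, (2)]
Let $\tilde h=\Id+q$ be the lift of $h$ to $V$. For $\xi\in\mathbb S^1$, let $y_\xi:V\to V/L(\xi)$ be the composition of $\tilde h$ with the projection. Suppose that $f=\alpha(\gamma)$ is Anosov, and let $\tilde f$ be a lift of $f$.

Let $z$ and $z'$ lie on the same stable leaf of $\tilde f$. Since $q$ is bounded, the sequence
$$\rho(f)^j\big(\tilde h(z)-\tilde h(z')\big)=\tilde h(\tilde f^j(z))-\tilde h(\tilde f^j(z')),\qquad j\geq0,$$
is bounded. So $\tilde h(z)-\tilde h(z')\in L(\gamma^-)$. This means that $y_{\gamma^-}$ is constant on stable leaves. Similarly $y_{\gamma^+}$ is constant on unstable leaves. A non zero covector cannot vanish on both the stable and the unstable subspace, so Theorem~\ref{th:WF}, applied to $f$ and $f^{-1}$, gives
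$$\mathrm{WF}(y_{\gamma^-})\cap\mathrm{WF}(y_{\gamma^+})=\emptyset.$$

Choose a conjugate $\delta$ of $\gamma$ such that the four points $\gamma^\pm$, $\delta^\pm$ are distinct. The diffeomorphism $\alpha(\delta)$ is Anosov, so the same equality holds for $\delta$. Given a non zero covector, we can therefore find $\xi\in\{\gamma^-,\gamma^+\}$ and $\xi'\in\{\delta^-,\delta^+\}$ such that it belongs neither to $\mathrm{WF}(y_\xi)$ nor to $\mathrm{WF}(y_{\xi'})$. The Lagrangians $L(\xi)$ and $L(\xi')$ are transverse, so $\tilde h$ is a linear function of $(y_\xi,y_{\xi'})$. Hence the covector does not belong to $\mathrm{WF}(\tilde h)$. This proves that $h$ is of class $C^\infty$.

The Jacobian of $h$ is a continuous $f$-invariant function. It is constant, because a volume preserving Anosov diffeomorphism of a connected manifold is transitive. Its value is the degree of $h$, which is $1$. So $h$ is a covering map of degree one, that is, a diffeomorphism.

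Finally, the smooth form $\omega'=(h^{-1})^*\omega$ is invariant by $A_f$. The orbit of a non zero frequency under the transpose of $\rho(f)$ grows exponentially in at least one time direction. Along this half orbit, smoothness makes the Fourier coefficients of $\omega'$ decrease faster than any exponential. On the other hand, invariance shows that the norm of each coefficient is at least a fixed positive multiple of the norm of the previous one. So these coefficients vanish, and $\omega'$ is constant. It is cohomologous to $\omega$, hence equal to $\omega$.
\end{proof}

\end{document}
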